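\documentclass[12pt]{article}
\usepackage{geometry,amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\D{\mathbb{D}^\infty}
\def\HH{\mathsf{H}}
\def\K{\mathcal{K}}
\def\I{\mathcal{I}}
\def\Rem{\mathcal{R}}
\def\e{\varepsilon}
\def\la{\lambda}
\def\bz{\mathbf{z}}
\def\bl{\boldsymbol{\ell}}
\DeclareMathOperator{\ran}{ran}

\title{Uniform sharp heat kernel estimates\\ for H\"ormander operators without Goh minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to multiplicative constants, the heat kernel $p_h(x,y)$ of every step-two H\"ormander operator on a compact manifold, uniformly in $x$, $y$ and $0<h\le1$. It is comparable to the integral of an explicit positive function over the covectors whose geodesics almost reach $y$. The estimate holds across the diagonal, the cut locus, abnormal minimizers and changes of rank, and the drift is arbitrary. In any step, it holds on every compact set of pairs not joined by a Goh minimizer. We deduce two-sided Gaussian bounds with the exact exponential factor and optimal polynomial factors, and global sharp estimates on a class of Carnot groups that includes groups of step three.
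\end{abstract}

\section{Introduction}

Let $M$ be a connected manifold of dimension $n$ with a smooth positive measure, and consider
\[
\Delta=\sum_{j=1}^m X_j^2+X_0,
\]
where the vector fields are smooth and $X_1,\dots,X_m$ are bracket generating. We assume that their Carnot--Carath\'eodory distance $d$ is complete. Let $V(x,r)$ be the volume of the ball $B(x,r)$, and let $p_h(x,y)$ be the minimal heat kernel. We say that $\Delta$ has \emph{step two} if the $X_j$ and $[X_i,X_j]$, $1\le i,j\le m$, span every tangent space. This class contains the sub-Laplacians of contact manifolds and of step-two groups, the Grushin operator $\Delta_x+|x|^2\Delta_u$, and their variable-coefficient analogues.

Our aim is to find the exact order of magnitude of $p_h(x,y)$ in all three variables at once. Let us recall what the general theory gives for self-adjoint $\Delta$ on a compact manifold. By D. Jerison and A. S\'anchez-Calle \cite{JSC},
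\begin{equation}\label{JSC}
\frac{c}{V(x,\sqrt h)}\,e^{-C d(x,y)^2/h}\le p_h(x,y)\le \frac{C}{V(x,\sqrt h)}\,e^{-c\, d(x,y)^2/h},\qquad 0<h\le 1.
\end{equation}
This is sharp only while $d^2/h$ is bounded. R. L\'eandre \cite{Le} proved that $4h\ln p_h\to-d^2$, and G. Ben Arous \cite{BA} obtained a full expansion off the cut locus. Using S. Molchanov's method \cite{Mo}, D. Barilari, U. Boscain and R. Neel \cite{BBN} treated cut points and showed that
\begin{equation}\label{BBN}
c\,h^{-n/2}e^{-d(x,y)^2/4h}\le p_h(x,y)\le C\,h^{-n+1/2}e^{-d(x,y)^2/4h}
\end{equation}
when no minimizer from $x$ to $y$ contains an abnormal segment. R. Neel and L. Sacchelli \cite{NS} made this analysis uniform on compact sets of such pairs. Where $\Delta$ is not elliptic, constant curves are abnormal, so these sets avoid the diagonal. They also avoid the nonconstant abnormal minimizers, which occur already in step two.

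Estimates that are sharp everywhere have been obtained on model spaces, from explicit integral formulas for the kernel. See \cite{BGG,Li07} for Heisenberg groups and \cite{El,Li10} for H-type groups. The Grushin operator was treated by H.-Q. Li \cite{Li12} and, in all dimensions, by Y. Chen, H.-Q. Li, J.-C. Tang and J.-Y. Yang \cite{CLTY}, where further references can be found. The latter paper is our starting point.

We prove one estimate that covers all step-two operators and uses no formula for the kernel. In higher step it holds away from the minimizers that satisfy the Goh condition. It is an estimate up to constants: we do not compute leading coefficients, and bringing it to closed form in a given example still requires a study of the exponential map.

The proof has two parts. First, a diffusion driven along a non-Goh path by a noise of size $\e$ spreads evenly over an ellipsoid whose axes lie between $\e^2$ and $\e$, however degenerate the path is. Second, Ekeland's variational principle \cite{Ek} assigns each almost minimizing path to a normal geodesic, with an exponential gain in their distance. This takes the place of a classification of critical points. Several tools are adapted from earlier work: the rescaled Malliavin calculus of \cite{Wa,Le}, Norris' lemma \cite{No}, the submersion criterion for positivity of densities \cite{BAL}, and the logarithmic transformation \cite{Fl}. The use of oscillating controls, and the link between the Goh condition and the Lipschitz continuity of $d^2$, come from \cite{AS,AL}.

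Section \ref{S2} states the results. Section \ref{S3} contains the geometric part of the proof, and Section \ref{S4} the probabilistic part. The lower and upper bounds are proved in Sections \ref{S5} and \ref{S6}, and their consequences in Section \ref{S7}.

\medskip\noindent\textbf{Notation.} We write $f\lesssim g$ for $f\le Cg$, and $f\sim g$ for $f\lesssim g\lesssim f$, also for quadratic forms. Constants never depend on $x$, $y$ or $h$. We fix a closed embedding $M\subset\R^D$ (the identity if $M=\R^n$) and use it to identify covectors with tangent vectors. The Euclidean norm and product are $|\cdot|$ and $\cdot$, and those of $\HH=L^2([0,1];\R^m)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$.

\section{Main results}\label{S2}

Fix $x,y\in M$. For a control $u\in\HH$, let $\Phi^u_{s,s'}$ be the flow of $\sum_j u_jX_j$ from time $s$ to time $s'$. Put
\[
q=F(u)=\Phi^u_{0,1}(x),\qquad Y_{j,s}=(\Phi^u_{s,1})_*X_j .
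\]
Then $dF(u)v=\sum_j\int_0^1v_j(s)Y_{j,s}(q)\,ds$. We call $u$ a \emph{minimizer} from $x$ to $y$ if $F(u)=y$ and $\|u\|=d(x,y)$. We call $u$ a \emph{Goh control} if the vectors
\[
Y_{j,s}(q),\quad [Y_{i,s},Y_{j,s}](q),\qquad 1\le i,j\le m,\quad 0\le s\le1,
\]
do not span $T_qM$. In step two there are no Goh controls, not even $u=0$.

Throughout, $\e=\sqrt{2h}$. Define the $D\times D$ matrices
\[
\Gamma(u)=dF(u)\,dF(u)^*=\sum_j\int_0^1Y_{j,s}(q)\otimes Y_{j,s}(q)\,ds,\qquad A(u)=\big(\e^2\Gamma(u)+\e^4\mathbb I\big)^{1/2},
\]
and let $\omega(u)$ be the determinant of $A(u)$ on $T_qM$.

For $\la\in T_x^*M$, let $(\gamma(s),\la(s))$ be the trajectory from $(x,\la)$ of the Hamiltonian $\frac12\sum_{j\ge1}(\la\cdot X_j)^2$. This normal geodesic has control $u_\la=(\la(s)\cdot X_j(\gamma(s)))_j$ and endpoint $E(\la)=\gamma(1)$. It satisfies
\begin{equation}\label{normal}
u_\la=dF(u_\la)^*\la(1),\qquad \|u_\la\|^2=\sum_{j=1}^m(\la\cdot X_j(x))^2 .
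\end{equation}
For $\rho>0$ we set
\begin{gather*}
S(\la)=\tfrac12\|u_\la\|^2+\la(1)\cdot\big(y-E(\la)\big),\\
\Lambda^\rho=\Big\{\la\in T_x^*M;\ |\la|\le\rho,\ \big|A(u_\la)^{-1}(y-E(\la))\big|\le\rho\Big\},\\
\I^\rho_h(x,y)=h^{-n}\int_{\Lambda^\rho}e^{-S(\la)/2h}\,d\la .
\end{gather*}
These objects are obtained by solving ordinary differential equations. They involve neither the distance nor $X_0$.

\begin{theorem}\label{main}
Let $\K\subset M\times M$ be a compact set, no pair of which is joined by a Goh minimizer. There is $\rho_0$ such that, for each $\rho\ge\rho_0$,
\begin{equation}\label{mainest}
p_h(x,y)\sim \I_h^\rho(x,y),\qquad \forall\,(x,y)\in\K,\ 0<h\le1 .
\end{equation}
In particular, if $M$ is compact and $\Delta$ has step two, then \eqref{mainest} holds for all $x,y\in M$.
\end{theorem}

The next theorem contains both \eqref{JSC} and \eqref{BBN} in step two, with no restriction on the pair of points.

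\begin{theorem}\label{gauss}
Let $\Delta$ have step two. For $x,y$ in a compact set and $0<h\le1$ we have, with $d=d(x,y)$,
\begin{equation}\label{gaussest}
\frac{(1+d^2/h)^{\frac n2}}{V(x,d+\sqrt h)}\,e^{-\frac{d^2}{4h}}\lesssim p_h(x,y)\lesssim\frac{(1+d^2/h)^{n-\frac12}}{V(x,d+\sqrt h)}\,e^{-\frac{d^2}{4h}} .
\end{equation}
\end{theorem}

Neither exponent can be improved. The first is attained off the cut locus \cite{BA}, and the second at antipodal points of the round sphere \cite{Mo}.

Suppose that $M=\R^n$, that $X_0=0$, and that the step-two system $X_1,\dots,X_m$ is homogeneous of degree one for a family of dilations. By scaling, Theorem \ref{main} then gives the order of $p_h(x,y)$ for all $x,y$ and all $h>0$, and \eqref{gaussest} holds globally. This applies to the Grushin operator and to the Heisenberg--Reiter groups discussed in \cite{CLTY}. One can also go beyond step two.

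\begin{corollary}\label{carnot}
Let $\Delta$ be a sub-Laplacian on a Carnot group with identity $o$ and layers $\mathfrak g_1,\mathfrak g_2,\dots$. Assume that $[v,\mathfrak g_k]=\mathfrak g_{k+1}$ for all $k\ge2$ and all $v\in\mathfrak g_1\setminus\{0\}$. Then \eqref{mainest} holds for $x=o$ and $d(o,y)=1$, which determines the order of the kernel everywhere. Moreover, \eqref{gaussest} holds for all $x,y$ and all $h>0$.
\end{corollary}

An example of step three is $\R^3\oplus\R^3\oplus\R$, with $[v,v']=v\times v'$ on $\mathfrak g_1$ and $[v,w]=v_1w_1+v_2w_2-2v_3w_3$ on $\mathfrak g_1\times\mathfrak g_2$.

\begin{corollary}\label{misc}
In the setting of Theorem \ref{main}, the following hold uniformly for $(x,y)\in\K$ and $0<h\le1$.

(i) For every minimizer $u$ from $x$ to $y$,
\begin{equation}\label{closed}
p_h(x,y)\gtrsim \det\nolimits_{T_yM}\big(h\,\Gamma(u)+h^2\,\mathbb I\big)^{-1/2}e^{-d(x,y)^2/4h}.
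\end{equation}
There is $c>0$ such that the reverse inequality also holds if $u=u_\la$ with $|\la|\le c$.

(ii) Replacing $X_0$ by any other smooth vector field changes $p_h(x,y)$ by a factor $\sim1$.

(iii) If $(x,y')\in\K$ and $|y-y'|\le h$, then $p_h(x,y)\sim p_h(x,y')$.
\end{corollary}

\begin{remark}\label{nec}
The hypothesis of Theorem \ref{main} cannot be dropped. For self-adjoint $\Delta$ on a compact manifold, \eqref{mainest} holds on all of $M\times M$ if and only if $\Delta$ has step two. See Section \ref{S7}.
\end{remark}

\section{Almost minimizing controls}\label{S3}

\subsection{Preliminaries}

We write $d=d(x,y)$ and first make two reductions. Proposition \ref{ekeland} will show that a minimizer equals $u_\la$ for some $|\la|\le\rho_0-1$. Hence $\I^\rho_h\sim1$ when $h$ is bounded below. The same is true of $p_h$, which is continuous and positive. So we may take $h$ small.

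We may also take $M$ compact. Let $U$ be a relatively compact domain containing $B(x,d+2)$ for all $(x,y)\in\K$. Embed a neighbourhood of $\overline U$ in a compact connected manifold. Extend the measure, the embedding and the vector fields, and add fields vanishing near $\overline U$ to keep the bracket condition. By the Markov property, both heat kernels differ from the Dirichlet kernel of $U$ by at most $C$ times the probability of leaving $U$ before time $h$; here we use that, by hypoellipticity, the kernels are bounded from $\partial U$ to $y$. By the Freidlin--Wentzell estimate this probability is $O(e^{-(d+1)^2/4h})$. The two integrals $\I^\rho_h$ differ only through covectors with $\|u_\la\|>d+1$. These contribute $O(e^{-(d^2+1/2)/4h})$, since
\begin{equation}\label{near}
|y-E(\la)|\lesssim\e,\qquad S(\la)=\tfrac12\|u_\la\|^2+O(\e)\qquad\text{on }\Lambda^\rho .
\end{equation}
Both errors are negligible in view of \eqref{closed} on the compact manifold.

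From now on $M$ is compact. We use two standard facts. On bounded sets of controls, $F$ and the flows have bounded derivatives of every order in $(x,u)$. If $u_k\to u$ weakly, then $\Phi^{u_k}_{s,s'}\to\Phi^u_{s,s'}$ in $C^\infty$, uniformly in $s,s'$. Put
\[
g(x,u)=\min_{\eta\in T_qM,\,|\eta|=1}\int_0^1\Big(\sum_j(\eta\cdot Y_{j,s}(q))^2+\sum_{i,j}(\eta\cdot[Y_{i,s},Y_{j,s}](q))^2\Big)ds .
\]
This function vanishes exactly at the Goh controls. On bounded sets it is Lipschitz, and continuous for weak convergence of $u$. By weak compactness there is $\delta\in(0,1)$ such that, for $(x,y)\in\K$,
\begin{equation}\label{delta}
\|u\|^2\le d^2+\delta,\quad |F(u)-y|\le\delta\quad\Longrightarrow\quad g(x,u)\ge\delta .
\end{equation}
We fix $R$ with $R^2\ge d^2+1$ on $\K$.

For $\la\in T_x^*M$ define $B(u)\la\in\HH$ by
\[
(B(u)\la)_j(s)=\la\cdot\big((\Phi^u_{0,s})^{-1}_*X_j\big)(x).
\]
Thus $B(u)$ is $dF(u)^*$ composed with the transport of covectors from $x$ to $q$, and $u_\la=B(u_\la)\la$.

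\begin{lemma}\label{cells}
Let $u,v,\la,\la'$ range over bounded sets, and let $K\ge1$.

(i) $\|u-u_\la\|\sim\|u-B(u)\la\|$.

(ii) If $\|u-v\|\le K\e$, then $\omega(u)\lesssim K^n\omega(v)$.

(iii) The set of $\la'$ with $\|u_{\la'}-u_\la\|\le K\e$ has measure $\lesssim K^n\e^{2n}/\omega(u_\la)$. It contains at most $CK^{2n}$ covectors whose controls are $\e$-separated.

(iv) The set of all $\la'$ with $|\la'-\la|\le1$ and $\|u_{\la'}-u_\la\|<\e/2$ has measure $\gtrsim\e^{2n}/\omega(u_\la)$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{volterra}
|(B(u)\la-B(v)\la)(s)|\lesssim|\la|\int_0^s|u-v| .
\end{equation}
Since $u-u_\la=(u-B(u)\la)+(B(u)-B(u_\la))\la$, Gronwall's lemma gives (i). In particular, $\|u_\la-u_{\la'}\|\sim\|B(u_\la)(\la-\la')\|$.

Consider the norm $|\xi|_u=\e^{-1}\|B(u)\xi\|+|\xi|$ on $T_x^*M$. Its unit ball has measure $\sim\e^{2n}/\omega(u)$. By \eqref{volterra}, $|\xi|_u\lesssim K|\xi|_v$ when $\|u-v\|\le K\e$, which proves (ii). For the norm $|\cdot|_{u_\la}$, the set in (iv) contains a ball of radius $c$, and the set in (iii) lies in a ball of radius $CK$. Two points $\la',\la''$ of the latter set satisfy
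\[
\|u_{\la'}-u_{\la''}\|\lesssim\e|\la'-\la''|_{u_{\la'}}\lesssim K\e|\la'-\la''|_{u_\la},
\]
and the bound on separated families follows.
\end{proof}

\subsection{The second variation}

Let $Q(v,v')=\frac12d^2F(u)(v,v')\in\R^D$ and $Q(v)=Q(v,v)$. Let $\mathcal B$ be the span of all the vectors $[Y_{i,s},Y_{j,s}](q)$. If $u$ is not a Goh control, then $\mathcal B+\ran dF(u)=T_qM$.

\begin{lemma}\label{second}
If $\HH'\subset\HH$ is a closed subspace of finite codimension, then the closure of $Q(\HH')$ contains $\mathcal B$.
\end{lemma}

\begin{proof}
The point $F(u+v)$ is the image of $q$ under the time-one flow of $\sum_jv_j(s)Y_{j,s}$. Hence
\[
Q(v)=\sum_l\int_0^1v_l(s)\,DY_{l,s}(q)\,\xi(s)\,ds,\qquad \xi(s)=\sum_l\int_0^sv_l(s')Y_{l,s'}(q)\,ds' .
\]
Fix $i\ne j$ and a smooth function $a$. For $\nu\in2\pi\mathbb N$ take $v^\nu=\sqrt{2\nu}\,(a(s)\cos(\nu s)e_i+\sin(\nu s)e_j)$. The $Y_{l,s}$ are absolutely continuous in $s$. Integration by parts and the Riemann--Lebesgue lemma give, uniformly in $s$,
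\[
\xi(s)=\sqrt{2/\nu}\,\big(a(s)\sin(\nu s)Y_{i,s}(q)-\cos(\nu s)Y_{j,s}(q)+Y_{j,0}(q)+o(1)\big).
\]
Therefore $Q(v^\nu)\to b=\int_0^1a(s)[Y_{i,s},Y_{j,s}](q)\,ds$.

For $f\in\HH$, Bessel's inequality gives $\sum_\nu\nu^{-1}\langle v^\nu,f\rangle^2<\infty$. So any finite set of bounded linear functionals tends to zero along a subsequence of $(v^\nu)$. Apply this to $\langle\cdot,f\rangle$ and to the components of $Q(\cdot,f)$, with $f$ in a basis of $(\HH')^\perp$. The projections $\tilde v^\nu$ on $\HH'$ then satisfy $Q(\tilde v^\nu)\to b$.

Every element of $\mathcal B$ is a finite sum of such vectors $b$. We approximate them one after another, each time in the subspace of $\HH'$ that is $Q$-orthogonal to the controls already chosen, and add the controls.
\end{proof}

\begin{lemma}\label{descent}
There is $C_1\ge1$ with the following property. If $\|u\|\le R$, $g(x,u)\ge\delta$, $y\in M$ and $\tau=|F(u)-y|\le1/C_1$, then some control $v$ satisfies
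\[
\|v-u\|\le C_1\sqrt\tau,\qquad\|v\|^2\le\|u\|^2+C_1\tau,\qquad|F(v)-y|\le\tau/2 .
\]
\end{lemma}

\begin{proof}
Suppose that $(x_k,u_k,y_k)$ is a counterexample for $C_1=k$, so that $0<\tau_k\to0$. Write $F_k$ for the endpoint map from $x_k$. Let $\HH_k=\ker dF_k(u_k)\cap u_k^\perp$, which has codimension at most $n+1$. Along a subsequence, $x_k\to x$, $u_k\to u$ weakly, and $(y_k-F_k(u_k))/\tau_k\to e\in T_qM$. We may also assume that orthonormal bases of $\HH_k^\perp$ converge weakly to vectors $f_1,\dots,f_l$.

Since $g(x,u)\ge\delta$, Lemma \ref{second} gives $v'\perp f_1,\dots,f_l$ and $v''\in\HH$ with
\[
|Q(v')+dF(u)v''-e|<1/4 .
\]
The projection $v'_k$ of $v'$ on $\HH_k$ tends to $v'$ in norm. Put $v_k=u_k+\sqrt{\tau_k}\,v_k'+\tau_kv''$. Then $\|v_k\|^2=\|u_k\|^2+O(\tau_k)$ and
\[
F_k(v_k)=F_k(u_k)+\tau_k\big(Q(v')+dF(u)v''+o(1)\big).
\]
For large $k$ this is a contradiction.
\end{proof}

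\subsection{Reduction to normal geodesics}

Fix $\kappa\ge C_1+2$ with $R^2/\kappa\le\min\{\delta,1/C_1\}$, and put
\[
\Psi(u)=\tfrac12\|u\|^2+\kappa\,|F(u)-y| .
\]

\begin{proposition}\label{ekeland}
There is $\rho_0$ such that the following holds for $(x,y)\in\K$. We have $\min\Psi=d^2/2$, and every minimizer from $x$ to $y$ equals $u_\la$ for some $|\la|\le\rho_0-1$. For each $0<\e\le1$ there is a finite family of covectors $|\la_\alpha|\le\rho_0$, with controls $u_\alpha$, such that:

(a) $g(x,u_\alpha)\ge\delta-C\e$ and $|E(\la_\alpha)-y|\le C\e$;

(b) $\sum_\alpha\omega(u_\alpha)^{-1}e^{-S(\la_\alpha)/\e^2}\lesssim\I_h^{\rho_0}(x,y)$;

(c) whenever $\Psi(u)\le(d^2+\delta)/2$, there is $\alpha$ with
\[
S(\la_\alpha)+\e\|u-u_\alpha\|\le\Psi(u)+C\e^2 .
\]
\end{proposition}

\begin{proof}
Call $u^*$ \emph{$\e$-critical} if $\Psi(u^*)\le(d^2+\delta)/2$ and $\Psi(v)\ge\Psi(u^*)-\e\|v-u^*\|$ for all $v\in\HH$. By Ekeland's principle \cite{Ek}, for each $u$ as in (c) there is an $\e$-critical $u^*$ with
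\begin{equation}\label{ek}
\Psi(u^*)+\e\|u-u^*\|\le\Psi(u).
\end{equation}

Let $u^*$ be $\e$-critical and $\tau=|F(u^*)-y|$. By the choice of $\kappa$ and \eqref{delta}, $g(x,u^*)\ge\delta$ and Lemma \ref{descent} applies. It gives $v$ with $\Psi(v)\le\Psi(u^*)-\tau$. Hence $\tau\le C_1\e\sqrt\tau$, that is,
\begin{equation}\label{hit}
|F(u^*)-y|\le C_1^2\e^2 .
\end{equation}
Directional derivatives at $u^*$ give $-\langle u^*,v\rangle\le\kappa|dF(u^*)v|+\e\|v\|$ for all $v$. By the Hahn--Banach theorem, $\|u^*-dF(u^*)^*\ell\|\le\e$ for some $|\ell|\le\kappa$. Lemma \ref{cells}(i) then provides a covector $\la=\la(u^*)$ with
\begin{equation}\label{kkt}
|\la|\le C_2,\qquad\|u^*-u_\la\|\le C_2\e .
\end{equation}

The function $\Psi$ is coercive and weakly sequentially lower semicontinuous, so it has a minimum point. Such a point is $\e$-critical for every $\e$. Letting $\e\to0$ in \eqref{hit} and \eqref{kkt} proves the first assertions, for any $\rho_0\ge C_2+1$.

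Next, let $u^*$ be $\e$-critical, $|\la'|\le C_2+1$ and $\|u^*-u_{\la'}\|\le(C_2+1)\e$. Taylor's formula and \eqref{hit} give
\[
y-E(\la')=dF(u_{\la'})(u^*-u_{\la'})+O(\e^2).
\]
The operators $\e A^{-1}dF$ and $\e^2A^{-1}$ have norm at most one. Using also \eqref{normal}, we obtain, for $\rho_0$ large enough,
\begin{equation}\label{inL}
\la'\in\Lambda^{\rho_0},\qquad S(\la')=\tfrac12\|u^*\|^2+O(\e^2)=\Psi(u^*)+O(\e^2).
\end{equation}

Among the covectors $\la(u^*)$ choose a maximal family $(\la_\alpha)$ with $\e$-separated controls. It is finite by Lemma \ref{cells}(iii). Part (a) follows from \eqref{hit} and \eqref{kkt}. Part (c) follows from \eqref{ek}, maximality and \eqref{inL}. The sets of Lemma \ref{cells}(iv) centred at the $\la_\alpha$ are disjoint. By \eqref{inL} they lie in $\Lambda^{\rho_0}$, and $S=S(\la_\alpha)+O(\e^2)$ on them. This proves (b).
\end{proof}

\section{Uniform density estimates along a path}\label{S4}

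Let $w$ be a Brownian motion in $\R^m$. For $v\in\HH$ we write $\langle v,w\rangle=\int_0^1v\cdot dw$, and we define $Lw$ componentwise for a bounded operator $L:\HH\to\R^D$. Let $a:[0,1]\times M\to\R^m$ range over a family of maps, piecewise continuous in time, whose spatial derivatives of each order are uniformly bounded. Consider
\begin{equation}\label{sde}
dZ_s=\sum_{j=1}^mX_j(Z_s)\big(a_j(s,Z_s)\,ds+\e\circ dw^j_s\big)+\frac{\e^2}2X_0(Z_s)\,ds,\qquad Z_0=x .
\end{equation}
Let $\gamma$ be the solution for $\e=0$, and put $u(s)=a(s,\gamma(s))$ and $q=\gamma(1)$. For $G$ in the Malliavin space $\D$, let $p^a[G](y)$ be the density of the measure $\E[G;Z_1\in dy]$. Thus $p^0[1]=p_h(x,\cdot)$. Fix $r_0>0$ so small that the orthogonal projection $\Pi$ onto $T_qM$ is a chart on $M\cap\{|z-q|<5r_0\}$, with bounds uniform in $q$.

\begin{proposition}\label{density}
For small $\e$ the densities $p^a[G]$ exist and are continuous. Moreover:

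(i) $p^a[1]\le C\e^{-C}$.

(ii) If $g(x,u)\ge\delta/2$, $|y-q|\le r_0$, and $G$ lies in a bounded subset of $\D$, then $|p^a[G](y)|\lesssim1/\omega(u)$.

(iii) If $a=u_\la$ with $\la\in\Lambda^\rho$ and $g(x,u_\la)\ge\delta/2$, then $p^a[1](y)\gtrsim_\rho1/\omega(u_\la)$.
\end{proposition}

\subsection{Preliminaries}

We denote by $\Xi\ge1$ any random variable whose moments of each order are bounded uniformly in all parameters. An event depending on $r\in(0,1)$ is \emph{negligible} if its probability is $O(r^k)$ for every $k$, with the same uniformity.

We use the following form of Malliavin's criterion. Let $\zeta\in(\D)^n$ have Malliavin matrix $\sigma$, and let $G\in\D$. Let $\tilde\sigma$ be a matrix with entries in $\D$, whose inverse has all moments, and which equals $\sigma$ on $\{G\neq0\}$. Then $\E[G;\zeta\in dz]$ has a smooth density. Its $C^1$ norm is bounded by a polynomial in finitely many Sobolev norms of $\zeta,G,\tilde\sigma$ and moments of $\tilde\sigma^{-1}$. This is the integration by parts of \cite[\S2.1]{Nu}, in which $\tilde\sigma$ may replace $\sigma$ because the derivative and the divergence are local operators \cite[\S1.3]{Nu}. We apply it with $G\chi(Z_1)$ in place of $G$, and with $\tilde\sigma=\sigma+(1-\chi_1(Z_1))\mathbb I$. Here $\chi,\chi_1$ are cutoffs in a chart, with $\chi=1$ on the ball of radius $2r_0$ and $\chi_1=1$ on the support of $\chi$. So $\sigma$ has to be bounded below only when $Z_1$ lies in the chart.

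Differentiating \eqref{sde} in $\e$ gives the usual expansion \cite{Wa}, uniformly in $\D$:
\begin{equation}\label{taylor}
Z_1=q+\e Lw+\e^2\Rem,\qquad\Rem=Z^{(2)}+O(\e)=O(1).
\end{equation}
Here $L:\HH\to T_qM$ is the differential at $v=0$ of the endpoint map of $\dot z=\sum_j(a_j+v_j)X_j$. If $a=u_\la$, then $L=dF(u_\la)$, and $Z^{(2)}$ is a constant plus an element of the second chaos with second derivative $2Q$. In that case $Z^{(2)}$ depends continuously on $(x,\la)$ in $L^2$.

For general $a$, pull $\eta\in T_q^*M$ back along $\gamma$ by the flow of $\sum u_jX_j$ and by that of $\sum a_jX_j$. Call the results $\eta(s)$ and $\tilde\eta(s)$. They solve linear equations which differ by the operator $\xi\mapsto\sum_j(\xi\cdot X_j)\,da_j$. Gronwall's lemma gives
\[
\sup_s|\eta(s)-\tilde\eta(s)|\lesssim\min\big\{\|(\eta\cdot X_j)_j\|,\ \|(\tilde\eta\cdot X_j)_j\|\big\}.
\]
Consequently $LL^*\sim\Gamma(u)$, and $g(x,u)$ changes by a bounded factor if it is computed with the second flow.

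The next lemma is a version of Norris' lemma that allows an arbitrary deterministic shift.

\begin{lemma}\label{norris}
Let $dY=\beta\,ds+\theta\cdot dw$ be a real It\^o process with $\sup|\beta|+\|\theta\|_{C^{1/3}}\le\Xi$. Uniformly in the deterministic function $\varphi\in L^2[0,1]$, the event
$\{\|\varphi+Y\|_{L^2}\le r^{10},\ \sup|\theta|\ge r\}$ is negligible.
\end{lemma}

\begin{proof}
Divide $[0,1]$ into intervals $I=[s_I,s_I+l]$ with $r^8/2\le l\le r^8$. By Burkholder's inequality,
\[
\sup_{s\in I}|Y_s-Y_{s_I}-\theta_{s_I}\cdot(w_s-w_{s_I})|\le l^{5/6}\,\Xi
\]
for each $I$. Outside a negligible event, all these suprema are at most $l^{3/4}$, and $\theta$ oscillates by at most $r/2$ on every $I$. On the rest of the event in the statement, some $I$ satisfies
\[
|\theta_{s_I}|\ge r/2,\qquad\|\varphi+Y_{s_I}+\theta_{s_I}\cdot(w-w_{s_I})\|_{L^2(I)}\le2r^{10}.
\]
Fix $I$ and condition on the past at time $s_I$. By Anderson's inequality and Brownian scaling, the probability of this is at most that of $\{\|w^1\|_{L^2[0,1]}\le8r\}$, which is negligible. There are $O(r^{-8})$ intervals.
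\end{proof}

Let $J_s:T_xM\to T_{Z_s}M$ be the Jacobian of the flow of \eqref{sde}. For $\xi\in T_x^*M$ and a vector field $W$, put $f_W(s)=\xi\cdot J_s^{-1}W(Z_s)$, and let $f(\xi)=(f_{X_1},\dots,f_{X_m})\in\HH$. A superscript $0$ refers to $\e=0$. For $W$ in a bounded set of smooth, possibly time-dependent, fields,
\begin{equation}\label{ff0}
\sup_s|f_W-f_W^0|\le\e\,\Xi\,|\xi| .
\end{equation}

\begin{lemma}\label{nondeg}
For small $\e$ we have $\inf_{|\xi|=1}\|f(\xi)\|\ge\e^C/\Xi$. If $g(x,u)\ge\delta/2$, then $\inf_{|\xi|=1}\|f(\xi)\|\ge\e/\Xi$.
\end{lemma}

\begin{proof}
Fix a unit covector $\xi$ and put $b=\sum a_jX_j$. For a time-independent $W$, It\^o's formula gives
\[
df_W=f_{[b,W]}\,ds+\e\sum_jf_{[X_j,W]}\,dw^j+\frac{\e^2}2f_{W'}\,ds,
\]
where $W'=[X_0,W]+\sum_j[X_j,[X_j,W]]$. By \eqref{ff0}, Lemma \ref{norris} applies to $Y=(f_W-f_W^0)/\e$ and $\varphi=f_W^0/\e$. Thus, outside a negligible event,
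\begin{equation}\label{step}
\|f_W\|_{L^2}\le\e r\quad\Longrightarrow\quad\sup_{j,s}|f_{[X_j,W]}(s)|\le r^{1/10}.
\end{equation}

Let $k_0$ be such that the brackets of length at most $k_0$ span $TM$, and put $\nu=2\cdot20^{k_0}$. Suppose that $r\le\e^\nu$ and $\|f(\xi)\|\le r$. The numbers $r_i=r^{20^{-i}}$, $i\le k_0$, satisfy $r_i\le\e r_i^{1/2}$. By induction and \eqref{step}, outside a negligible event the brackets $W$ of length $i+1$ satisfy $\|f_W\|_{L^2}\le r_i$. But the sum of these norms is at least $1/\Xi$. Hence $\{\|f(\xi)\|\le r\}$ is negligible for $r\le\e^\nu$. An $r^2$-net of the unit sphere now gives the first assertion.

Assume $g(x,u)\ge\delta/2$. We claim that $\{\|f(\xi)\|\le\e r\}$ is negligible for all $r$. Only $r>\e^\nu$ remains. In that range $\{\Xi>\e^{-1/2}\}$ is negligible. So \eqref{step} and \eqref{ff0} show that, outside a negligible event, $\|f(\xi)\|\le\e r$ forces all $f^0_{X_j}$ and $f^0_{[X_i,X_j]}$ to be $O(r^{1/10}+\sqrt\e)$ in $L^2$. For small $r$ and $\e$ this contradicts the bound on $g$. The claim follows.

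To pass to the infimum we take a net for the norm $|\xi|_*=\e^{-1}\|f^0(\xi)\|+|\xi|$. By \eqref{ff0}, $\|f(\xi)\|\le\e\,\Xi\,|\xi|_*$ for all $\xi$. Let $|\xi|_*=1$. If $|\xi|\ge\sqrt r$, the claim shows that $\{\|f(\xi)\|\le\e r\}$ is negligible. If $|\xi|<\sqrt r$, the same follows from $\e^{-1}\|f(\xi)\|\ge1-\sqrt r-\Xi\sqrt r$. The unit sphere of $|\cdot|_*$ has an $r^2$-net with $O(r^{-2n})$ points. Hence $\|f(\xi)\|\ge\e|\xi|_*/\Xi\ge\e|\xi|/\Xi$ for all $\xi$ at once.
\end{proof}

\subsection{Proof of Proposition \ref{density}}

For $\eta\in\R^D$, the Malliavin derivative of $\eta\cdot Z_1$ is $\e f(\xi)$, where $\xi=J_1^*(\eta|_{T_{Z_1}M})$. The first part of Lemma \ref{nondeg} and Malliavin's criterion, applied in a chart around any point of $M$, give continuity and (i).

\medskip\noindent\emph{Proof of (ii).} Put $A=A(u)$ and
\[
\zeta=A^{-1}\Pi(Z_1-q)=Tw+P\,\Pi\Rem,\qquad T=\e A^{-1}L,\quad P=\e^2A^{-1}|_{T_qM}.
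\]
Since $LL^*\sim\Gamma(u)$, we have $TT^*+P^2\sim\mathbb I$ on $T_qM$. In particular $\zeta$ is bounded in $\D$. Let $\eta\in T_qM$, and let $N(\eta)$ be the norm of the Malliavin derivative of $\eta\cdot\zeta$. The last expression for $\zeta$ gives $N(\eta)\ge\|T^*\eta\|-\Xi|P\eta|$. When $Z_1$ lies in the chart, Lemma \ref{nondeg} gives $N(\eta)\ge\e^2|A^{-1}\eta|/\Xi=|P\eta|/\Xi$. Together these yield $N(\eta)\ge|\eta|/\Xi$.

So the density of $\E[G\chi(Z_1);\zeta\in dz]$ is bounded in $C^1$. The map $y\mapsto A^{-1}\Pi(y-q)$ has Jacobian $\sim1/\omega(u)$, and (ii) follows.

\medskip\noindent\emph{Proof of (iii).} We must bound the density of $\E[\chi(Z_1);\zeta\in dz]$ from below on $\{|z|\le\rho\}$. Take any sequence of data with $\e_k\to0$, and identify the tangent spaces with $\R^n$. Along a subsequence $(x_k,\la_k)\to(x,\la)$, $P_k\to P$, and $T_k\to T$ weakly. We may also assume that the covariance of $(T_k-T)w$ converges. This Gaussian vector is asymptotically independent of $w$. Hence $\zeta_k$ converges in law to
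\[
\zeta_\infty=\hat T\hat w+P\,\Pi Z^{(2)}(w).
\]
Here $\hat w=(w,w')$ with $w'$ an independent standard Gaussian vector, $\hat T:\HH\oplus\R^n\to\R^n$ extends $T$, and $\hat T\hat T^*+P^2=\mathbb I$. By the $C^1$ bound, the densities converge locally uniformly to a continuous density of $\zeta_\infty$. It suffices to show that the latter is positive everywhere.

Put $\mathcal V=\ran P$, so that $\ran\hat T+\mathcal V=\R^n$. If $\mathcal V=0$, then $\zeta_\infty$ is a nondegenerate Gaussian vector, and we are done. Otherwise, note that $P\,dF(u_\la)=\lim\e_kT_k=0$. Since $u_\la$ is not a Goh control, $P\mathcal B=\mathcal V$. By Lemma \ref{second} we can choose successively controls $v_1,\dots,v_{2l}\in\ker T$, where $l=\dim\mathcal V$, which are pairwise orthogonal and $Q$-orthogonal, and such that the vectors $b_i=P\Pi Q(v_i)$ are as close as we like to the elements of a basis of $\mathcal V$ and their negatives. Then the $b_i$ span $\mathcal V$, and $\sum_i(t_i^0)^2b_i=0$ for some $t^0$ with positive entries.

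Condition on the component of $\hat w$ orthogonal to $\ran\hat T^*$ and to the $v_i$. The remaining variables $c\in\ran\hat T^*$ and $t\in\R^{2l}$ have a nondegenerate Gaussian law, and
\[
\zeta_\infty=\hat Tc+\sum_it_i^2b_i+e(c,t),
\]
where $e$ is a $\mathcal V$-valued polynomial that is affine in $t$. Given $z\in\R^n$, choose $c$ with $z-\hat Tc\in\mathcal V$. Substitute $t=Kt'$ and let $K\to\infty$. After division by $K^2$, the equation $\zeta_\infty=z$ in $\mathcal V$ becomes a small perturbation of $\sum_i(t'_i)^2b_i=0$, for which $t^0$ is a regular solution. So $z$ has a preimage at which $(c,t)\mapsto\zeta_\infty$ is a submersion.

The conditional probability of $\{|\zeta_\infty-z|<r\}$, divided by $r^n$, therefore has a positive lower limit as $r\to0$, almost surely. By Fatou's lemma the density at $z$ is positive. \qed

\section{Proof of Theorem \ref{main}: the lower bound}\label{S5}

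Let $\rho\ge\rho_0$ and $\Lambda'=\{\la\in\Lambda^\rho;\ \|u_\la\|^2\le d^2+\delta\}$. This compact set contains the covector of a minimizer. By \eqref{near} and \eqref{delta}, $g(x,u_\la)\ge\delta$ on $\Lambda'$ for small $\e$.

Let $K\ge1$ be a constant, to be fixed below. Choose $\la_1$ minimizing $S$ on $\Lambda'$, remove all $\la$ with $\|u_\la-u_{\la_1}\|<K\e$, and repeat. We obtain a finite family $(\la_\alpha)$ with $K\e$-separated controls $u_\alpha$, and $S(\la_1)\le d^2/2$. We claim that
\begin{equation}\label{sumlow}
\I_h^\rho(x,y)\lesssim K^n\sum_\alpha\omega(u_\alpha)^{-1}e^{-S(\la_\alpha)/\e^2}.
\end{equation}
For the integral over $\Lambda'$ this is Lemma \ref{cells}(iii). On $\Lambda^\rho\setminus\Lambda'$ we have $S\ge d^2/2+\delta/4$ by \eqref{near}, so that part is absorbed by the term $\alpha=1$.

Let $\Omega_\alpha$ be the event that $\beta\mapsto\e\langle u_\beta,w\rangle-\frac12\|u_\beta\|^2$ has a strict maximum at $\beta=\alpha$. These events are disjoint. On $\Omega_\alpha$ we make the Cameron--Martin shift $dw\mapsto dw+\e^{-1}u_\alpha\,ds$. It turns the diffusion with $a=0$ into the diffusion $Z$ with $a=u_\alpha$. It turns $\Omega_\alpha$ into
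\[
\{g_\beta<\sigma_\beta/2\ \text{ for all }\beta\ne\alpha\},\qquad\sigma_\beta=\frac{\|u_\beta-u_\alpha\|}\e,\quad g_\beta=\frac{\langle u_\beta-u_\alpha,w\rangle}{\|u_\beta-u_\alpha\|}.
\]
By \eqref{normal} and \eqref{taylor}, the logarithm of the Cameron--Martin factor is
\[
-\frac{\|u_\alpha\|^2}{2\e^2}-\frac{\langle u_\alpha,w\rangle}\e=-\frac{\frac12\|u_\alpha\|^2+\la_\alpha(1)\cdot(Z_1-E(\la_\alpha))}{\e^2}+\la_\alpha(1)\cdot\Rem .
\]
Put
\[
G_\alpha=1-K^{-2}|\Rem|^2-\sum_{\beta\ne\alpha}(2g_\beta/\sigma_\beta)^{2n+2}\le1 .
\]
Where $G_\alpha>0$, the shifted event occurs and $|\Rem|<K$. Testing against nonnegative functions that concentrate at $y$, we get
\[
p_h(x,y)\ge e^{-CK}\sum_\alpha e^{-S(\la_\alpha)/\e^2}\,p^{u_\alpha}[G_\alpha](y).
\]
Lemma \ref{cells}(iii) gives $\sum_{\beta\neq\alpha}\sigma_\beta^{-2n-2}\lesssim K^{-2}$. Apply Proposition \ref{density}(iii) to the constant $1$, and Proposition \ref{density}(ii) to $|\Rem|^2$ and to each $g_\beta^{2n+2}$. This yields
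\[
p^{u_\alpha}[G_\alpha](y)\ge(c-CK^{-2})/\omega(u_\alpha),
\]
with $c$ and $C$ independent of $K$. Fix $K$ large. Then \eqref{sumlow} gives $p_h(x,y)\gtrsim\I^\rho_h(x,y)$. \qed

\section{Proof of Theorem \ref{main}: the upper bound}\label{S6}

Since $\I^\rho_h$ increases with $\rho$, we take $\rho=\rho_0$. In this section $(\la_\alpha)$ is the family of Proposition \ref{ekeland}.

\subsection{A change of measure}

Let $C_3$ be a Lipschitz constant for all flows $\Phi^u_{s,s'}$ with $\|u\|\le R$, and put $\kappa'=\kappa C_3+1$. Let $N$ be a large integer, to be fixed now, and put $s_i=i/N$. For $z\in M$ and a control $v$ on $[0,1/N]$, let $F_z(v)$ be the endpoint of the corresponding path from $z$.

For $N$ large and $\ell\in\R^D$ with $|\ell|\le\kappa'+1$, the method of characteristics gives a solution of
\[
\partial_s\phi+\tfrac12\sum_{j=1}^m(X_j\phi)^2=0\quad\text{on }[0,1/N]\times M,\qquad\phi(1/N,z)=\ell\cdot z,
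\]
smooth in $(s,z,\ell)$. Put $a^\ell=(X_j\phi)_j$ and $\phi_\ell=\phi(0,\cdot)$. Along a path with control $v$ we have $\frac d{ds}\phi=\frac12|v|^2-\frac12|v-a^\ell|^2$. Hence
\begin{equation}\label{value}
\phi_\ell(z)=\max_v\big\{\ell\cdot F_z(v)-\tfrac12\|v\|^2\big\}.
\end{equation}
The maximum is attained at the control $v_{z,\ell}$ generated by the feedback $a^\ell$. It follows that
\begin{equation}\label{foc}
\nabla_\ell\,\phi_\ell(z)=F_z(v_{z,\ell}),\qquad v_{z,\ell}=dF_z(v_{z,\ell})^*\ell .
\end{equation}
These are normal controls, so $|v_{z,\ell}|\lesssim|\ell|$ independently of $N$. For controls of $L^1$ norm at most one, $\|dF_z(v)-dF_z(v')\|\le CN^{-1}\|v-v'\|$, with $C$ independent of $N$. So by \eqref{foc} we can fix $N$ such that
\begin{equation}\label{stab}
\|v_{z,\ell}-v_{z,\ell'}\|\le2\,\|dF_z(v_{z,\ell})^*(\ell-\ell')\|,\qquad|\ell|,|\ell'|\le\kappa' .
\end{equation}

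For $\bz=(z_0,\dots,z_N)$ with $z_0=x$ and $z_N=y$, and for $\bl=(\ell_1,\dots,\ell_N)$ with $|\ell_i|\le\kappa'$, put
\[
\Sigma_{\bl}(\bz)=\sum_{i=1}^N\big(\ell_i\cdot z_i-\phi_{\ell_i}(z_{i-1})\big),\qquad\Sigma(\bz)=\max_{\bl}\Sigma_{\bl}(\bz).
\]
Let $a(\bl)$ be the feedback that uses $a^{\ell_i}$ on $[s_{i-1},s_i]$. Let $\mu$ be the measure $\prod_ip_{h/N}(z_{i-1},z_i)\,dz_1\cdots dz_{N-1}$. Its total mass is $p_h(x,y)$.

By It\^o's formula and the equation for $\phi$, the Girsanov density that turns $a=0$ into $a=a(\bl)$ is
\[
\exp\Big(\frac1\e\int_0^1a\cdot dw-\frac1{2\e^2}\int_0^1|a|^2ds\Big)=\exp\Big(\frac{\Sigma_{\bl}(Z_{s_0},\dots,Z_{s_N})}{\e^2}+O(1)\Big).
\]
Therefore, for every real $t$,
\begin{equation}\label{tilt}
\mu\{\Sigma_{\bl}>t\}\lesssim e^{-t/\e^2}\,p^{a(\bl)}[1](y).
\end{equation}
At first this holds for almost every $y$. It then holds for every $y$, since the left side is lower semicontinuous in $y$ and the right side is continuous.

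\subsection{Decomposition of the integral}

We first dispose of the set $\{\Sigma>(d^2+\delta)/2\}$. Since $\Sigma_{\bl}$ is Lipschitz in $\bl$, it is covered by a bounded number of sets $\{\Sigma_{\bl}>d^2/2+\delta/4\}$. By \eqref{tilt} and Proposition \ref{density}(i), its measure is at most $C\e^{-C}e^{-(d^2/2+\delta/4)/\e^2}$. This is $\lesssim\I_h^{\rho_0}$ by Proposition \ref{ekeland}(b), because part (c), applied to a minimizer, gives an $\alpha$ with $S(\la_\alpha)\le d^2/2+C\e^2$.

Now let $\Sigma(\bz)\le(d^2+\delta)/2$. Choose a maximizing $\bl=\bl(\bz)$. Let $u=u(\bz)$ be the concatenation of the controls $v_i=v_{z_{i-1},\ell_i}$, and put
\[
e_i=z_i-F_{z_{i-1}}(v_i),\qquad e(\bz)=\sum_i|e_i| .
\]
By \eqref{foc}, $e_i$ is the gradient of $\Sigma_{\bl}$ in $\ell_i$. Maximality over the ball gives $\ell_i\cdot e_i=\kappa'|e_i|$, and so
\[
\Sigma(\bz)=\tfrac12\|u\|^2+\kappa'e(\bz).
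\]
In particular $\|u\|\le R$. Hence $|z_i-\Phi^u_{0,s_i}(x)|\le C_3\,e(\bz)$ for all $i$, and $\Sigma(\bz)\ge\Psi(u)+e(\bz)$. Take the index $\alpha$ given by Proposition \ref{ekeland}(c), and the integer $K\ge1$ with
\[
K-1\le\e^{-1}\|u-u_\alpha\|+\e^{-2}e(\bz)<K .
\]
Let $\mathcal Z_{\alpha,K}$ be the set of those $\bz$ which lead to the pair $(\alpha,K)$. On it,
\begin{equation}\label{gain}
\Sigma(\bz)\ge S(\la_\alpha)+(K-C)\e^2 .
\end{equation}

\begin{lemma}\label{net}
There are at most $CK^{2ND}$ points $\bz'\in\mathcal Z_{\alpha,K}$ such that every $\bz\in\mathcal Z_{\alpha,K}$ satisfies $\Sigma_{\bl(\bz')}(\bz)\ge\Sigma(\bz)-C\e^2$ for one of them.
\end{lemma}

\begin{proof}
Let $L_i$ be the differential of the endpoint map of the $i$-th interval along the geodesic with covector $\la_\alpha$. On $\R^{ND}$ consider the norm
\[
|\bl|_\alpha=\sum_i\big(\e^{-1}\|L_i^*\ell_i\|+|\ell_i|\big).
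\]
For $\bz\in\mathcal Z_{\alpha,K}$, the points $z_i$ and the controls $v_i$ are within $CK\e$ of those of the geodesic. Hence $\|dF_{z_{i-1}}(v_i)-L_i\|\lesssim K\e$. By \eqref{foc}, $L_i^*\ell_i$ is then within $CK\e$ of the restriction of $u_\alpha$ to the $i$-th interval. So the set of all $\bl(\bz)$ has diameter $O(K)$ for $|\cdot|_\alpha$. It therefore contains a $K^{-1}$-net with at most $CK^{2ND}$ points.

Let $\bl=\bl(\bz)$ and $|\bl-\bl'|_\alpha\le K^{-1}$, and put $v_i'=v_{z_{i-1},\ell_i'}$. By \eqref{stab}, $\|v_i-v_i'\|\lesssim\e$. Taylor's formula at the maximum point $v'_i$ in \eqref{value} gives
\[
\phi_{\ell_i'}(z_{i-1})\le\ell_i'\cdot F_{z_{i-1}}(v_i)-\tfrac12\|v_i\|^2+C\e^2 .
\]
Thus $\Sigma_{\bl}(\bz)-\Sigma_{\bl'}(\bz)\le\sum_i(\ell_i-\ell_i')\cdot e_i+C\e^2\lesssim\e^2$, because $e(\bz)<K\e^2$.
\end{proof}

Let $\bz'$ be one of these points and $\bl'=\bl(\bz')$. Let $\tilde u$ be the control generated from $x$ by the feedback $a(\bl')$. The broken path through $\bz'$ follows the same feedback, with jumps of total size $e(\bz')$. Gronwall's lemma gives $\|\tilde u-u(\bz')\|\lesssim e(\bz')$, and so $\|\tilde u-u_\alpha\|\lesssim K\e$. We claim that
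\begin{equation}\label{poly}
p^{a(\bl')}[1](y)\lesssim K^C/\omega(u_\alpha).
\end{equation}
If $K\le\e^{-1/2}$ and $\e$ is small, Proposition \ref{ekeland}(a) shows that Proposition \ref{density}(ii) applies to $\tilde u$. Then \eqref{poly} follows from Lemma \ref{cells}(ii). If $K>\e^{-1/2}$, it follows from Proposition \ref{density}(i), since $\omega\lesssim1$.

By \eqref{gain} and Lemma \ref{net}, $\mathcal Z_{\alpha,K}$ is covered by $CK^{2ND}$ open sets $\{\Sigma_{\bl'}>S(\la_\alpha)+(K-C)\e^2\}$. Using \eqref{tilt}, \eqref{poly} and Proposition \ref{ekeland}(b), we conclude that
\[
\mu\{\Sigma\le(d^2+\delta)/2\}\lesssim\sum_\alpha\frac{e^{-S(\la_\alpha)/\e^2}}{\omega(u_\alpha)}\sum_{K\ge1}K^Ce^{-K}\lesssim\I_h^{\rho_0}(x,y).
\]
This completes the proof of Theorem \ref{main}. \qed

\section{Gaussian bounds and other consequences}\label{S7}

\subsection{Proof of Corollary \ref{misc}}

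A minimizer $u=u_\la$ is $\e$-critical. By \eqref{inL}, the set in Lemma \ref{cells}(iv) lies in $\Lambda^{\rho_0}$, and $S=d^2/2+O(\e^2)$ on it. This gives \eqref{closed}.

If $|\la|\le c$ with $c$ small, the Hamilton--Jacobi equation of Section \ref{S6} with $\ell=\la(1)$ has a smooth solution on all of $[0,1]$. Its characteristic through $y$ is the given geodesic. So \eqref{tilt} holds with $N=1$, and $\Sigma_\ell(x,y)=d^2/2$. Proposition \ref{density}(ii) now gives the reverse inequality.

Part (ii) holds because $\I_h^\rho$ does not involve $X_0$. For (iii), the set $\Lambda^\rho$ for $y$ lies in the set $\Lambda^{\rho+1}$ for $y'$, and $S$ changes by $O(h)$. \qed

\subsection{Proof of Theorem \ref{gauss}}

Put $r=d+\sqrt h$, and let $G_x=\sum_{j\ge1}X_j(x)\otimes X_j(x)$ act on $T_xM$. The ball-volume formula of \cite{NSW} and the Cauchy--Binet formula give, in step two,
\[
V(x,r)\sim\det\Big(r^2G_x+r^4\sum_{i,j}[X_i,X_j](x)^{\otimes2}\Big)^{1/2}\sim r^n\det(G_x+r^2\mathbb I)^{1/2}.
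\]
For a minimizer $u$, \eqref{volterra} with $v=0$ gives $B(u)^*B(u)\lesssim G_x+d^2\mathbb I$. Hence $\omega(u)\lesssim(\e/r)^nV(x,r)$, and the lower bound follows from \eqref{closed}.

For the upper bound let $\la\in\Lambda^\rho$. By the definition of $A$,
\[
y-E(\la)=\e\,dF(u_\la)v+\e^2z\qquad\text{with }\|v\|^2+|z|^2\le\rho^2 .
\]
The control $u=u_\la+\e v$ therefore satisfies
\begin{equation}\label{Su}
F(u)=y+O(\e^2),\qquad S(\la)=\tfrac12\|u\|^2+O(\e^2).
\end{equation}
Since $\Psi(u)\ge d^2/2$, we have $\|u\|^2\ge d^2-C\e^2$. As $(\|u\|-d)^2\le|\,\|u\|^2-d^2|$, it follows that
\[
S(\la)\ge\tfrac12d^2+\tfrac14(\|u_\la\|-d)^2-C\e^2 .
\]
Let $W(s)$ be the measure of $\{|\la|\le\rho;\ \|u_\la\|\le s\}$. By \eqref{normal}, $W(s)/s^n$ is nonincreasing, and $W(r)\lesssim r^n\det(G_x+r^2\mathbb I)^{-1/2}$. For $k\ge1$, the shell $\{(k-1)\e\le\|u_\la\|\le k\e\}$ thus has measure at most
\[
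\frac nk\,W(k\e)\lesssim\frac\e r\,W(r)\,(1+|k-d/\e|)^{n+1}.
\]
Summing over $k$, we obtain
\[
\I_h^\rho(x,y)\lesssim\e^{-2n}\,\frac\e r\,W(r)\,e^{-d^2/4h}\lesssim\frac{(r/\e)^{2n-1}}{V(x,r)}\,e^{-d^2/4h}.
\]
This is the upper bound in \eqref{gaussest}. \qed

\subsection{Proof of Corollary \ref{carnot} and Remark \ref{nec}}

Suppose that $u\ne0$ is a Goh control on the group. Let $s_0$ be an $L^2$-Lebesgue point with $v=u(s_0)\neq0$. The Goh property is preserved by restriction, translation and dilation, and it is closed. The controls $u(s_0+\tau\,\cdot)$ tend to the constant $v$ as $\tau\to0$, so $v$ is a Goh control. This means that a nonzero covector annihilates $e^{s\,\mathrm{ad}\,v}(\mathfrak g_1+\mathfrak g_2)$ for all $s$. It then annihilates $\mathfrak g_1$ and every $(\mathrm{ad}\,v)^k\mathfrak g_2=\mathfrak g_{k+2}$, which is impossible.

So Theorem \ref{main} applies to $\K=\{o\}\times\{y;\ d(o,y)=1\}$. On this set $r\sim1$, and the proof of Theorem \ref{gauss} gives \eqref{gaussest} without using the step. Translation and dilation cover the region $h\le d^2$. For $h>d^2$ one has $p_h(x,y)\sim1/V(x,\sqrt h)$ by the classical Gaussian bounds \cite{VSC}.

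Finally, consider Remark \ref{nec}. Let $k$ be the rank of $G_x$, and take $y=x$. In any step, \eqref{Su} gives $S(\la)\ge\frac14\|u_\la\|^2-C\e^2$ on $\Lambda^\rho$. Hence $\I^\rho_h(x,x)\lesssim h^{-n+k/2}$. On the other hand, \eqref{JSC} and \cite{NSW} give $p_h(x,x)\sim h^{-Q_x/2}$, where $Q_x$ is the homogeneous dimension at $x$. We have $Q_x\ge2n-k$, with equality only if the brackets of length at most two span $T_xM$. So \eqref{mainest} fails at $(x,x)$ whenever the step at $x$ exceeds two. \qed

\end{document}
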